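\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theoremN}{Theorem}[section]
\newtheorem{propositionN}[theoremN]{Proposition}
\newtheorem{lemmaN}[theoremN]{Lemma}
\theoremstyle{definition}
\newtheorem{definitionN}[theoremN]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Aug}{\mathrm{Aug}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}

\title{The Aganagic--Vafa Conjecture for Rational Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

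\begin{document}

\begin{abstract}
The Aganagic--Vafa conjecture is the HOMFLY-PT counterpart of the AJ conjecture. It predicts that the classical limit of the recurrence for the colored HOMFLY-PT polynomials of a knot cuts out the augmentation variety of knot contact homology. We prove this for every rational knot $K_{u/v}$. We also show that the augmentation polynomial is irreducible, and that the minimal recurrence has order exactly $(u+1)/2$, unless $v$ is a nontrivial square root of $1$ modulo $u$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The antisymmetric-colored HOMFLY-PT polynomials $P_j(q,a)$ of a knot $K$ satisfy a linear recurrence in $j$ \cite{GLL}. For rational knots one can see this from the Links-Quivers Correspondence \cite{KRSS,SW}, whose quiver Higgins \cite{Hi} has described by winding numbers in the punctured plane. Higgins closes by asking whether such finite descriptions bear on conjectures like the AJ conjecture \cite{Ga}, which identifies the classical limit of the colored Jones recurrence with the A-polynomial. We take up that question for the HOMFLY-PT polynomials themselves.

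Let $\widehat A_K(q,a,M,L)$ be the minimal recurrence, where $M$ multiplies by $q^j$ and $L$ shifts $j$. Its value $A^Q_K$ at $q=1$ is the \emph{$Q$-deformed A-polynomial}. Knot contact homology \cite{EENS,Ng} provides a second polynomial in three variables, the \emph{augmentation polynomial} $\Aug_K(\lambda,\mu,Q)$. The two are compared by a substitution
\begin{equation}\label{subst}
\mu=M^{\pm2},\qquad Q=a^{\pm2},\qquad L=\pm\lambda\,\mu^rQ^s .
\end{equation}
The exponents in the first two formulas have the same sign, fixed by one's convention for mirror images. The monomial in the last formula accounts for the framing and normalization of $P_j$. We call an irreducible factor \emph{essential} if it involves $\lambda$.

\begin{conjecture}[Aganagic--Vafa \cite{AV}; see also \cite{AENV,Ng}]\label{AVconj}
For every knot $K$, after a substitution \eqref{subst}, the polynomials $A^Q_K$ and $\Aug_K$ have the same essential factors.
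\end{conjecture}

This is the mirror symmetry statement for the conormal Lagrangian of $K$. It has been checked by computation for various torus knots and twist knots \cite{AV,FGS,NRZS}. Arguments from holomorphic curves are given in \cite{AENV,EN}. Webster and Zaimi \cite{WZ} relate knot contact homology to the classical limit of a module of relations among the $P_j$, which reduces the conjecture to properties of that module. Two difficulties remain. The classical limit of the minimal recurrence could have extra factors, and the sequence $P_j$ could fail to detect some component of the augmentation variety. We resolve both for rational knots.

\begin{theorem}\label{mainthm}
Conjecture \ref{AVconj} holds for every rational knot $K_{u/v}$.
\end{theorem}

For most rational knots we obtain more. Call $K_{u/v}$ \emph{exceptional} if $v^2\equiv1$ but $v\not\equiv\pm1\pmod u$.

\begin{theorem}\label{irredthm}
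If $K=K_{u/v}$ is not exceptional, then $\Aug_K$ has exactly one essential factor over $\C$. This factor has degree $(u+1)/2$ in $\lambda$ and occurs exactly once in $A^Q_K$, and $\widehat A_K$ has order $(u+1)/2$. If $K$ is exceptional, then $\Aug_K$ has at most two essential factors over $\Q$.
\end{theorem}

We do not determine the multiplicity in $A^Q_K$ of the second factor of an exceptional knot, and we do not compute the exponents $r,s$.

The proof has three parts. First, the augmentations of $K_{u/v}$ are the zeros of one polynomial $F(y,\mu,Q)$, monic of degree $(u+1)/2$ in $y$. Second, at $(\mu,Q)=(-1,1)$ the roots of $F$ are dihedral representations, and these collide modulo the primes dividing $u$. A first-order computation at the collisions shows that $F$ has at most two factors, and that a second factor must cross the first. Third, we quantize $F$ in a Kauffman bracket skein algebra. The sequence $P_j$ detects the first factor directly, and a local argument at the crossing forces it to detect the second.

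Several ingredients have precedents. Bounding a recurrence by a finitely generated skein module is L\^e's approach to the AJ conjecture \cite{Le}, and prime determinants are used to prove irreducibility in \cite{LZ}. Cornwell \cite{Co} describes augmentations by pseudo-reflections when $Q=1$. Our local argument is a formal version of the use of L\"uroth's theorem by Christopher and Marde\v si\'c \cite{CM}.

\bigskip
\noindent\textbf{Structure of Paper} Section \ref{bgrd} fixes conventions. In Section \ref{platsec} we describe augmentations in terms of plats and construct $F$. Section \ref{compsec} treats the factors of $F$, and Section \ref{recsec} treats the recurrence and proves the theorems. Section \ref{symsec} concerns the symmetric colors.

\section{Background}\label{bgrd}

A \emph{monomial} will mean an expression $\pm\mu^rQ^s$ with $r,s\in\Q$. We write $\doteq$ for equality up to a monomial.

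\subsection{Rational Knots}
The knot $K=K_{u/v}$, with $u$ odd, is the plat closure of a braid $\beta\in B_4$. After adding half twists to the cups and caps, we may assume that strands $1$ and $3$ point upward at both ends. Each cap joins two strands that come from different cups.

Essential simple closed curves on the $4$-punctured sphere correspond to primitive vectors of $\Z^2$ up to sign. Let $\bs$, $\bt$ and $\bs+\bt$ be the curves around strands $(1,2)$, $(2,3)$ and $(1,3)$ at the bottom. Let $\bs'$, $\bt'$ and $\bs'+\bt'$ be the corresponding curves at the top. Then
\begin{equation}\label{slopes}
\bs'=v\,\bs+u\,\bt,\qquad \bt'=w\,\bs+\bar v\,\bt,\qquad v\bar v-uw=1.
\end{equation}
Other conventions replace $v$ by $\pm v^{\pm1}$ modulo $u$, which does not affect our statements.

\subsection{The Recurrence}
We use the unreduced $\bigwedge^j$-colored invariant $P_j(q,a)$. At $a=q^N$ its value on the unknot is the balanced quantum binomial ${N\brack j}$. The operator $\widehat A_K=\sum_k c_k(q,a,M)L^k$ has coprime polynomial coefficients, and has minimal order among the operators that annihilate $P_j$ for all large $j$.

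\subsection{The Augmentation Polynomial}\label{ngsec}
We recall the definition from \cite{Ng}. Let $K$ be the closure of $B\in B_n$, and take variables $a_{ik}$ for $i\neq k$. Let $\bU$ and $\bL$ be the upper and lower unitriangular matrices with entries $a_{ik}$, and put
\[
\bA=\bU-\mu\bL,\qquad \widehat\bA=Q\bU-\mu\bL .
\]
The braid acts on the $a_{ik}$ by an automorphism $\phi_B$, and $\phi_B(\bA)=\Phi^L_B\bA\Phi_B^R$ for certain invertible matrices $\Phi^L_B,\Phi^R_B$. For a generator $\sigma_k$, the matrix $\Phi^L$ replaces rows $(r_k,r_{k+1})$ by $(r_{k+1}-a_{k+1,k}r_k,\,r_k)$, and $\Phi^R$ replaces columns $(c_k,c_{k+1})$ by $(c_{k+1}-a_{k,k+1}c_k,\,c_k)$. An \emph{augmentation} is a solution of
\begin{equation}\label{ngeq}
\widehat\bA=\Lambda\Phi_B^L\bA,\qquad \bA=\widehat\bA\Phi_B^R\Lambda^{-1},\qquad \bA=\Lambda\phi_B(\bA)\Lambda^{-1},
\end{equation}
where $\Lambda=\mathrm{diag}(\Lambda_1,1,\dots,1)$ and $\Lambda_1\doteq\lambda$. Conjugating by diagonal matrices, we may allow any diagonal $\Lambda$ with $\det\Lambda\doteq\lambda$.

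The polynomial $\Aug_K$ is the reduced equation of the two-dimensional part of the closure of the set of triples $(\lambda,\mu,Q)$ that admit an augmentation. Its essential factors are therefore determined by the values of $\lambda$ that occur over $\overline{\Q(\mu,Q)}$.

\section{Augmentations of Plats}\label{platsec}

\subsection{Configurations of Pseudo-Reflections}
We work over an algebraically closed field of characteristic $0$. Call a pair $(\mu,Q)$ of nonzero elements \emph{good} if $1,\mu,Q$ are distinct. An upward strand has weight $\mu_i=\mu$, and a downward strand has weight $\mu_i=Q/\mu$.

A \emph{configuration} on $2b$ strands consists of a $b$-dimensional space $V$, vectors $e_i\in V$ and covectors $f_i\in V^*$ such that
\[
f_i(e_i)=1-\mu_i,\qquad m_1m_2\cdots m_{2b}=Q,\qquad\text{where } m_i=1-e_if_i .
\]
Note that $\det m_i=\mu_i$. Braids act by Hurwitz moves: $\sigma_i$ replaces the pairs in positions $i,i+1$ by $(m_ie_{i+1},f_{i+1}m_i^{-1})$ and $(e_i,f_i)$. Expanding the product gives the classical identity
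\begin{equation}\label{coxeter}
m_1\cdots m_n=1-e\,U^{-1}f .
\end{equation}
Here $e$ is the row of vectors, $f$ is the column of covectors, and $U$ is the upper unitriangular matrix with entries $f_i(e_k)$ for $i<k$.

\begin{definitionN}
A \emph{representation} of an oriented plat $\beta\in B_{2b}$ is a configuration with $e_{2i-1}=e_{2i}$ for all $i$, whose image $(e',f')$ under $\beta$ has $f'_{2i-1}$ proportional to $f'_{2i}$ for all $i$. Its \emph{holonomy} is the product over the caps of the ratios $f'_{\rm down}/f'_{\rm up}$.
\end{definitionN}

\begin{lemmaN}\label{cuplem}
Let $(\mu,Q)$ be good, and suppose $e_{2i-1}=e_{2i}$ for all $i$. Then the $e_{2i}$ form a basis of $V$. The matrix $n_i=m_{2i-1}m_{2i}$ multiplies $e_{2i}$ by $Q$ and fixes the other basis vectors. The transposed statement holds for caps.
\end{lemmaN}

\begin{proof}
Write $n_i=1-e_{2i}h_i$. Applying \eqref{coxeter} to the $n_i$ gives $eU^{-1}h=1-Q$. So $e$ is invertible and $he=(1-Q)U$. The matrices $he$ and $U$ agree above the diagonal, so both are diagonal.
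\end{proof}

\begin{propositionN}\label{platprop}
Let $\beta$ be a plat presentation of a rational knot $K$, and let $(\mu,Q)$ be good. Up to one common monomial, the holonomies of the representations of $\beta$ are the values of $\lambda$ at the augmentations of $K$ over $(\mu,Q)$.
\end{propositionN}

\begin{proof}
By Birman's theorem \cite{Bi}, two plats of the same knot are related by stabilizations $\beta\mapsto\beta\sigma_{2b}^{-1}$ and by multiplication on either side by the Hilden subgroup. That subgroup is generated by $\sigma_1$, $\sigma_2\sigma_1^2\sigma_2$ and the $\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}$. We show that these moves change the set of holonomies only by a monomial, and then treat braid closures. Orientations cause no ambiguity, since $K$ is invertible.

\emph{Hilden moves.} The move $\sigma_1$ multiplies one $e_i$ by its neighbor's weight. Under each of the other generators, the two vectors of a cup are either moved by the same matrix, or one of them is moved by the matrix $n_i$ of another cup, which fixes it by Lemma \ref{cuplem}. So the cup conditions are preserved, up to rescaling by monomials. The caps are handled by transposing.

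\emph{Stabilization.} Up to a Hilden move, the stabilized plat is obtained as follows. Add a cup with strands $t,t'$ on the right, apply $\beta$, and slide the new cup between the last two old strands $r,s$. The last two caps then join $r$ to $t$ and $t'$ to $s$. Thus $\mu_t=\mu_s$ and $\mu_{t'}=\mu_r$.

Write $V=V_0\oplus\langle e^*\rangle$, where $V_0$ is spanned by the old vectors and $e^*=e_t=e_{t'}$. Then
\[
n:=m_tm_{t'}=1-e^*(f_t+\mu_sf_{t'})=1\oplus Q,
\]
so $f_t=-\mu_sf_{t'}$ on $V_0$. Sliding the cup only replaces $f_s$ by $f_sn$. Hence a representation of the new plat restricts on $V_0$ to a representation of $\beta$, with the same holonomy up to a monomial.

Conversely, take a representation of $\beta$ on $V_0$, with $f_r=\kappa f_s$ at the top. Extend these two covectors by
\[
f_r(e^*)=1-\mu_s,\qquad f_s(e^*)=-\frac{1-\mu_r}{\kappa\mu_r},
\]
and put $f_t=f_r$ and $f_{t'}=-\mu_s^{-1}\kappa f_sn$. Then $m_tm_{t'}=n$, and the two new cap conditions hold. Moreover
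\[
f_r(m_rm_se^*)=\mu_r\big(f_r(e^*)-\kappa(1-\mu_s)f_s(e^*)\big)=f_r(e^*),
\]
so $m_rm_se^*-e^*$ lies in $V_0\cap\ker f_r$. By Lemma \ref{cuplem}, this space is spanned by the $Q$-eigenvectors of the other $b-1$ caps. We can therefore extend the covectors of those caps to $e^*$, keeping their ratios, so that the product of all the old $m_i$ fixes $e^*$. This is a representation of the new plat.

\emph{Braid closures.} The closure of $B\in B_n$ has upward strands $1,\dots,n$, downward strands $\bar n,\dots,\bar1$, and nested cups and caps. Sliding cups as above turns the standard cups into nested ones without changing any $e_i$ or any upward $f_i$. So the cup conditions become $e_{\bar i}=e_i$, with the upward $f_i$ arbitrary. In the same way the cap conditions become $f_{\bar i}\parallel f_i'$.

In the basis $e_1,\dots,e_n$, write the matrix of upward covectors as $\bA=\bU-\mu\bL$. The Hurwitz moves are the row and column operations of Section \ref{ngsec}, so $f'=\Phi_B^L\bA$ and $e'=\Phi^R_B$. By \eqref{coxeter}, $m_1\cdots m_n=\mu\bU^{-1}\bL$. Hence $m_{\bar n}\cdots m_{\bar 1}=Q\mu^{-1}\bL^{-1}\bU$. By \eqref{coxeter} again and uniqueness of triangular factorizations, the downward covectors form the matrix $-\mu^{-1}\widehat\bA$.

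The cap conditions now say exactly that $\widehat\bA=\Lambda\Phi^L_B\bA$ for a diagonal matrix $\Lambda$, and the holonomy is $\doteq\det\Lambda$. So every augmentation gives a representation. Conversely, given a representation, the transposed computation at the top shows that the matrix $(f_{\bar i}(e_{\bar k}))=-\mu^{-1}\widehat\bA$ also equals $-\mu^{-1}\Lambda\phi_B(\widehat\bA)\Lambda^{-1}$. This is equivalent to the third equation in \eqref{ngeq}. The second equation follows from the first and the third.
\end{proof}

From now on, $\lambda$ denotes the holonomy.

\subsection{The Polynomial $F$}
Let $\beta\in B_4$ be as in Section \ref{bgrd}. By Lemma \ref{cuplem}, the configurations that satisfy the cup conditions have $e_1=e_2$ and $e_3=e_4$ equal to the standard basis vectors, with
\begin{equation}\label{eline}
m_1=\begin{pmatrix}\mu&x_1\\0&1\end{pmatrix},\quad m_1m_2=\begin{pmatrix}Q&0\\0&1\end{pmatrix},\quad
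m_3=\begin{pmatrix}1&0\\x_2&\mu\end{pmatrix},\quad m_3m_4=\begin{pmatrix}1&0\\0&Q\end{pmatrix}.
\end{equation}
We use these formulas for all $\mu,Q\neq0$. Put $y=x_1x_2$ and
\[
F=f_1'\wedge f_2',\qquad F^*=e_1'\wedge e_2' .
\]
Both are invariant under rescaling of the cups, so they lie in $\Z[\mu^{\pm1},Q^{\pm1},y]$. By \eqref{coxeter},
\begin{equation}\label{FFstar}
FF^*=\det(1-m_1'm_2')=1+Q-\tr(m_1'm_2').
\end{equation}

The curve $\bs'$ is cut by $\bs$ into $2u$ essential arcs, which lie alternately in the two pairs of pants. Each arc contributes $m_1^{\pm1}$ or $m_3^{\pm1}$, multiplied on both sides by diagonal matrices with monomial entries. So \eqref{FFstar} has degree $u$ in $y$, and its leading coefficient is a monomial. The leading coefficients of $F$ and $F^*$ are therefore monomials too.

\begin{lemmaN}\label{goodlem}
Let $(\mu,Q)$ be good and $FF^*=0$. Then the $m_i$ have no common invariant line. If $F=0$, then $F^*\ne0$ and $f_3'\parallel f_4'$. Thus the representations of $\beta$ correspond to the zeros of $F$.
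\end{lemmaN}

\begin{proof}
An invariant line is a coordinate axis. The eigenvalues of $(m_1,\dots,m_4)$ on it are $(\mu,Q/\mu,1,1)$ or $(1,1,\mu,Q/\mu)$. Then $m_1'm_2'$ has eigenvalue $\mu$ or $Q/\mu$ on it. This is impossible, because its eigenvalues are $1$ and $Q$.

The matrix $m_3'm_4'=Q(m_1'm_2')^{-1}$ has eigenvalue $1$, so $f_3'\parallel f_4'$ or $e_3'\parallel e_4'$. If $F=0$ and $e_3'\parallel e_4'$, then $\ker f_1'=\langle e_3'\rangle$ is invariant. If $F^*=0$ and $f'_3\parallel f_4'$, then $\ker f_3'=\langle e_1'\rangle$ is invariant. Neither can happen.
\end{proof}

Dividing each $m_i$ by $\sqrt{\mu_i}$ gives an $SL_2$ representation of the $4$-punctured sphere. Let $\tau_{\mathbf r}$ denote the trace of the curve $\mathbf r$. The characters with the given boundary traces form a cubic surface with coordinates $\tau_\bs,\tau_\bt,\tau_{\bs+\bt}$. The plane $\tau_\bs=Q^{1/2}+Q^{-1/2}$ meets it in two lines. The \emph{$e$-line} is given by \eqref{eline}, and the \emph{$f$-line} is given by the same formulas with $m_1$ and $m_3$ transposed. Multiplying matrices, we find that on them
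\begin{equation}\label{lines}
\tau_{\bs+\bt}-2=-Q^{\pm1/2}\Big(\tau_\bt-\frac{\mu+Q/\mu}{\sqrt Q}\Big),
\end{equation}
with the upper sign on the $e$-line. The $e$-line has coordinate $y$, and $\sqrt Q\,\tau_\bt=\mu+Q/\mu-y/\mu$ on it. For good $(\mu,Q)$, the zeros of $F$ are the points of the bottom $e$-line that lie on the top $f$-line, and the zeros of $F^*$ are those that lie on the top $e$-line.

\begin{lemmaN}\label{mainbranch}
Exactly one irreducible factor $F_1$ of $FF^*$ vanishes at $(y,\mu,Q)=(0,1,1)$. It divides $F$, it is defined over $\Q$, and it stays irreducible over $\C$ when roots of $\mu$ and $Q$ are adjoined. For generic $Q$, exactly one root $y_1(\mu,Q)$ of $FF^*$ tends to $0$ as $\mu\to1$. This is the only root of $F$ at which $\lambda$ has a pole along $\mu=1$.
\end{lemmaN}

\begin{proof}
At $\mu=Q=1$, the matrices $m_1'$ and $m_2'$ are conjugates of $m_1^{\pm1}$ and $m_3^{\pm1}$, in some order. So $FF^*=\pm y+O(y^2)$, and $(0,1,1)$ is a smooth rational point of $\{FF^*=0\}$.

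Two curves through this point lie in $\{F=0\}$. On $\{\mu=1,\ y=0\}$ we may take $f_1=f_3=0$. On $\{Q=1,\ y=(1-\mu)^2\}$ all the $f_i$ are proportional. If $\mu^rQ^s$ is an $n$-th power in the function field of $\{F_1=0\}$, then restricting to these curves shows that $n$ divides $r$ and $s$. This gives the irreducibility statement.

Finally, take $x_1=x_2=\sqrt y$ and let $\mu\to1$. The covectors of the downward strands have nonzero limits. Those of the upward strands tend to $0$ if $y\to0$, and have nonzero limits otherwise.
\end{proof}

\section{The Factors of $F$}\label{compsec}

\subsection{Dihedral Points}
We restrict to the slice $Q=\mu^2$, on which all four weights are equal. Put
\[
\xi=-\tau_\bt=y/\mu^2-2=Z+Z^{-1}.
\]
Let $f(\xi,\mu)\in\Z[\mu^{\pm1}][\xi]$ be the restriction of $F$, scaled to be monic.

\begin{lemmaN}\label{firstorder}
We have $f(\xi,-1)=Z^{-(u+1)/2}(Z-1)(Z^u-1)$. In the ring $\Z[Z]/(1+Z+\dots+Z^{u-1})$,
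\begin{equation}\label{derivative}
\mu\,\partial_\mu f(\xi,-1)=Z^{-(u+1)/2}(Z-1)\,G(Z),\qquad G(Z)=v\,\frac{Z+1}{Z-1}+\frac{Z^{\bar v}+1}{Z^{\bar v}-1}.
\end{equation}
\end{lemmaN}

The right side makes sense because $(Z^{\bar v}-1)/(Z-1)$ is a unit in this ring.

\begin{proof}
Put $\mu=-e^\epsilon$. For curves $\mathbf r,\mathbf r'$ that form a basis of $\Z^2$, Fricke's identity gives
\[
\tau_{\mathbf r+\mathbf r'}+\tau_{\mathbf r-\mathbf r'}+\tau_{\mathbf r}\tau_{\mathbf r'}=2(1+\mu)^2/\mu=O(\epsilon^2).
\]
Consider a family of points on the bottom $e$-line. Write $\tau_\bt=-2\cos\vartheta$, with $\sin\vartheta\neq0$, and $\tau_{\bs+\bt}=-2\cos(\vartheta+\varphi)$. Equation \eqref{lines} reads $2-\tau_{\bs+\bt}=e^{\epsilon}(2-\tau_\bt)$. So we may take
\[
\varphi=-\epsilon\cot(\vartheta/2)+O(\epsilon^2).
\]
Also $\tau_\bs=-2\cos\varphi+O(\epsilon^2)$. By Fricke's identity and induction, $\tau_{k\bs+l\bt}=-2\cos(k\varphi+l\vartheta)+O(\epsilon^2)$ for all curves.

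At $\epsilon=0$ this gives $FF^*=2-Z^u-Z^{-u}$, where $Z=e^{i\vartheta}$. If $Z^u=1$ and $Z\ne1$, then the $m_i$ generate a finite dihedral group. In that case $m_1'm_2'$ has trace $2$ and finite order, so $m_1'=m_2'$ and both $F$ and $F^*$ vanish. At $Z=1$ we have $y=(1-\mu)^2$, so $F$ vanishes. Counting degrees gives the formula for $f(\xi,-1)$.

Now follow a root of $F$ starting from such a dihedral point, with $\vartheta=\vartheta_0+\epsilon\vartheta_1+O(\epsilon^2)$. It lies on the top $f$-line, so $2-\tau_{\bs'+\bt'}=e^{-\epsilon}(2-\tau_{\bt'})$. By \eqref{slopes}, this says
\[
v\varphi+u\vartheta\equiv\epsilon\cot(\bar v\vartheta_0/2)+O(\epsilon^2)\pmod{2\pi}.
\]
Therefore $u\vartheta_1=v\cot(\vartheta_0/2)+\cot(\bar v\vartheta_0/2)=iG(Z)$. Differentiating $f=0$ proves \eqref{derivative} at every $u$-th root of unity $Z\ne1$, and hence in the stated ring.
\end{proof}

In particular, $F$ has degree $(u+1)/2$ in $y$ and is squarefree. The proof shows that $F^*$ is squarefree as well.

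\subsection{Reduction Modulo Primes}
The roots of $f(\xi,-1)$ are simple, and they fall into Galois orbits indexed by the order $n\mid u$ of $Z$. The $\Q$-irreducible factors of $F$ can be taken monic with integer coefficients, and each orbit belongs to exactly one of them. Write $n\approx n'$ if two orders belong to the same factor. The order $1$ belongs to $F_1$.

Let $\ell$ be a prime with $\ell^e\,\|\,u$ and $e\geq1$, and let $n\mid u$ be prime to $\ell$. Let $\zeta\in\overline{\mathbb F}_\ell$ have order $n$. Modulo $\ell$, each of the orbits $n,n\ell,\dots,n\ell^e$ passes through the point
\[
p_\zeta=(\zeta+\zeta^{-1},-1)
\]
of the curve $f=0$. Call $(n,\ell)$ \emph{special} if $n>1$ and, for one choice of sign, $v\equiv\pm1\pmod n$ and $v\equiv\mp1\pmod\ell$.

\begin{lemmaN}\label{modl}
If $(n,\ell)$ is not special, then some $p_\zeta$ is a smooth point of $f=0$ modulo $\ell$, and $n\approx n\ell\approx\dots\approx n\ell^e$. If $(n,\ell)$ is special, then $p_\zeta$ is an ordinary double point, and $n\ell\approx\dots\approx n\ell^e$.
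\end{lemmaN}

\begin{proof}
Only one factor can pass through a smooth point. If $n=1$, then \eqref{derivative} has the value $2v+2/\bar v\equiv4v\ne0$ at $Z=1$, so the point is smooth.

Let $n>1$ and suppose that every $p_\zeta$ is singular. Then $G(\zeta)=0$ for all $\zeta$ of order $n$. Put $\alpha=(\bar v+1)/2$ and $\gamma=(\bar v-1)/2$ in $\Z/n$. Clearing denominators gives
\begin{equation}\label{fourterm}
(1+\bar v)(\zeta^\alpha-\zeta^{-\alpha})=(\bar v-1)(\zeta^\gamma-\zeta^{-\gamma}).
\end{equation}
If $\alpha=0$ or $\gamma=0$, this says that $(n,\ell)$ is special. Otherwise both sides are nonzero. Since $n$ is odd, we may divide \eqref{fourterm} for $\zeta^2$ by \eqref{fourterm} for $\zeta$, and we get $\zeta^\alpha+\zeta^{-\alpha}=\zeta^\gamma+\zeta^{-\gamma}$. Then $\alpha=\pm\gamma$. This is impossible, because $\alpha-\gamma=1$ and $\alpha+\gamma=\bar v$ are units.

Now let $(n,\ell)$ be special. Then $G(\zeta)=0$, and
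\[
G'(\zeta)=-\frac{2(v+\bar v)}{(\zeta-1)^2}\neq0 .
\]
Modulo $\ell$, both $f(\xi,-1)$ and $1+\dots+Z^{u-1}$ vanish to order $\ell^e\ge3$ at this point. So \eqref{derivative} may be differentiated there, and at $p_\zeta$ we have $f_\xi=f_\mu=f_{\xi\xi}=0$ and $f_{\xi\mu}\neq0$. Thus $p_\zeta$ is an ordinary double point, and one of its two branches meets the line $\mu=-1$ with multiplicity one. An orbit $n\ell^i$ with $i\geq1$ contributes multiplicity $\ell^{i-1}(\ell-1)\geq2$. So all these orbits belong to the factor that contains the other branch.
\end{proof}

\begin{propositionN}\label{factorprop}
If $K$ is not exceptional, then $F\doteq F_1$. If $K$ is exceptional, then $F$ has at most one other factor over $\Q$. Every complex component of $\{F=0\}$ other than $\{F_1=0\}$ contains a point at which $F_1=0$, $\partial_yF_1\neq0$, and $(\mu,Q)$ is good.
\end{propositionN}

\begin{proof}
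Call an order $n$ \emph{pure} if $v\equiv\pm1\pmod n$, and \emph{mixed} otherwise. From a pure order we can remove the primes one at a time without meeting a special pair. So every pure order is $\approx1$. A multiple of a mixed order is mixed, so by Lemma \ref{modl} every mixed order is $\approx u$. Hence there are at most two factors.

If $v\equiv\pm1\pmod u$, then all orders are pure. If $v^2\not\equiv1\pmod u$, then some prime power $\ell^e\,\|\,u$ is mixed, and $u\approx\ell^e\approx1$. In both cases $F\doteq F_1$.

Suppose then that $F\doteq F_1F_2$. Write $u=u_+u_-$ with $v\equiv\pm1\pmod{u_\pm}$, and take $n=u_+$ and $\ell\mid u_-$. The order $n$ belongs to $F_1$, and the orders $n\ell^i$ with $i\ge1$ belong to $F_2$. So modulo $\ell$, the restrictions of $F_1$ and $F_2$ to the slice cross transversally at $p_\zeta$, and $\partial_yF_1\ne0$ there.

By Hensel's lemma, $p_\zeta$ lifts to a common zero with algebraic coordinates, at which $\partial_yF_1\neq0$ and $\mu\equiv-1$ modulo $\ell$. We have $\mu\neq-1$ there, since $f(\xi,-1)$ has simple roots. So $(\mu,\mu^2)$ is good. The complex components of $\{F_2=0\}$ are Galois conjugate, so each contains a conjugate of this point.
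\end{proof}

\subsection{Examples: The Trefoil and $7_4$}
For the trefoil we may take $(u,v)=(3,-2)$, and then $f=(\xi+1+\mu)^2+\mu(\xi+2)$. At $\mu=-1$ this is $(\xi-2)(\xi+1)$. Both sides of \eqref{derivative} equal $1$ at $\xi=-1$.

The first exceptional knot is $7_4=K_{15/4}$. The orders $1,3,5$ are pure and account for four roots of $F$. The order $15$ is mixed and accounts for the other four. The special pairs are $(3,5)$ and $(5,3)$.

\section{The Recurrence}\label{recsec}

\subsection{Step 1: A Skein Model}
Let $A$ be the Kauffman variable, and put $q=A^2$. We take $N$ even and $0\le j\le N$. We work with functions of $(j,N)$ valued in $\C(A)$, modulo those supported on finitely many lines. The field $\C(A,M,a^{1/2})$ acts on these by $M=q^j$ and $a^{1/2}=A^N$. A recurrence in this sense is the same thing as a recurrence for generic $a$ and large $j$. Adjoining $A$ and $a^{1/2}$ does not change the minimal one, since both commute with $L$.

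Write $A=-e^{\hbar/2}$, and let a bar denote the value at $\hbar=0$. We use two localizations of $\C[A^{\pm1},M^{\pm1},a^{\pm1/2}]$. In $R$ we invert the elements whose bar has no zero with $(\mu,Q)$ good. In the discrete valuation ring $R'$ we invert all elements with nonzero bar. Let $k=\C(M,a^{1/2})$ be the residue field of $R'$.

Form a trivalent graph from the plat as follows. Put a vertex on each cup and cap, join the two bottom vertices by an edge, and join the two top vertices by an edge. Color the two new edges $N$, the upward strands $j$, and the downward strands $N-j$. The lower half of the graph is a vector $\psi$ in the skein space of a ball with four colored points, and the upper half is a covector $\psi'$. We use the conventions of \cite{KL}.

\begin{lemmaN}\label{howe}
We have
\[
P_j(q,q^N)=\kappa(j,N)\,{N\brack j}^2\,\frac{\langle\psi',\psi\rangle}{[N+1]},
\]
where $\kappa(j+1,N)/\kappa(j,N)$ is $\pm1$ times a fixed product of powers of $A$, $M$ and $a^{1/2}$.
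\end{lemmaN}

\begin{proof}
Let $\mathbb V$ be the irreducible $U_q(\mathfrak{gl}_4)$-module of highest weight $(N,N,0,0)$, and let $k_1+\dots+k_4=2N$. By skew Howe duality \cite{CKM}, the $\mathfrak{sl}_N$-invariants in $\bigotimes_i\bigwedge^{k_i}$ form the weight space of $\mathbb V$ of weight $(k_i)$. By symmetric Howe duality \cite{TL,RT}, so do the $\mathfrak{sl}_2$-invariants in $\bigotimes_iS^{k_i}$. In both cases a crossing acts as the quantum Weyl group element, times a sign and a power of $q$ whose exponents are quadratic in the two colors. (Terms of the form $j^2/N$ cancel against the framing correction.)

Regard a downward $\bigwedge^j$-colored strand as an upward $\bigwedge^{N-j}$-colored one. Let $\mathbf v\in\mathbb V$ span the weight space $(N,0,N,0)$. Up to such scalars, $P_j$ is the coefficient of $\mathbf v$ in the vector obtained from $\mathbf v$ by applying two divided powers of lowering operators (the cups), then the braid, and then two divided powers of raising operators (the caps).

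On the $\mathfrak{sl}_2$ side, $\mathbf v$ is an $N$-colored arc, whose closure is $\pm[N+1]$. The divided powers split and merge its ends. A split followed by a merge is ${N\brack j}$, whereas the same composition of Kauffman--Lins vertices is $1$. This accounts for the factor ${N\brack j}^2$.
\end{proof}

Let $\mathcal S$ be the skein algebra of the $4$-holed sphere over $R$, with each boundary curve set equal to the scalar by which it acts. By \cite{BP}, it is generated by the curves $X,Y,Z$ of slopes $\bs,\bt,\bs+\bt$. They satisfy
\begin{equation}\label{BPrel}
qXY-q^{-1}YX=(q^2-q^{-2})Z+(q-q^{-1})c_Z
\end{equation}
and its cyclic permutations, where $c_X,c_Y,c_Z$ are polynomials in the boundary curves. At $\hbar=0$, the algebra $\mathcal S$ becomes the coordinate ring of the cubic surface $\Omega=0$ of Section \ref{platsec}, and a curve becomes minus its trace \cite{Bu,BP}. By \eqref{BPrel}, the Poisson bracket $\{g,h\}$ is a nonzero constant times $\det(dg,dh,d\Omega)$. Write $X',Y',Z'$ for the generators at the top.

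The skein space of the ball has a basis indexed by the color $c=N,N-2,\dots$ of the middle edge. On it, $X$ acts by $\chi_c=-q^{c+1}-q^{-c-1}$. A curve that meets $X$ in $2i$ points changes $c$ by at most $2i$, and the off-diagonal entries of $Y$ are nonzero \cite{KL}. The vector $\psi$ is the basis vector with $c=N$.

\begin{lemmaN}\label{linelem}
The module $\mathcal S\psi$ is free over $R$ with basis $Y^i\psi$, $i\geq0$, and its structure constants are regular at $M=1$. For one choice of sign in \eqref{subst}, the following hold. The reduction of $\mathcal S\psi$ at $\hbar=0$ is the coordinate ring of the bottom $e$-line. The covector $\psi'$ is killed by $X'-\chi_N$ and by a second element, and the reductions of these two elements cut out the top $f$-line.
\end{lemmaN}

\begin{proof}
Write $Y\psi=d\psi+\psi_1$, where $\psi_1$ has middle color $N-2$. By \eqref{BPrel}, $Z\psi=d'\psi+c_1\psi_1$ with
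\[
c_1=\frac{q\chi_{N-2}-q^{-1}\chi_N}{q^2-q^{-2}}=-a^{-1}.
\]
The relations also give $\chi_Nd=[2]d'+c_Z$ and $\chi_Nd'=[2]d+c_Y$. So $d,d'\in R$, with the denominator $\chi_N^2-[2]^2$, which does not involve $M$. Thus $Z\psi=(-a^{-1}Y+c_2)\psi$ for some $c_2\in R$.

By \eqref{BPrel}, the generators commute up to units and terms of lower degree. Induction on degree then gives $\mathcal S\psi=R[Y]\psi$. The vectors $Y^i\psi$ are independent, because the off-diagonal entries of $Y$ are nonzero.

The reduction is thus a line of slope $-a^{-1}$ in the cubic surface, lying in the plane $X=\bar\chi_N$. The same computation for $\psi'$ gives a line of slope $-a$. Now compare with \eqref{lines}.
\end{proof}

We identify $\mathcal S\psi$ with $R[Y]=R[y]$. Define
\[
J(g)=\kappa(j,N)\,{N\brack j}^2\,\frac{\langle\psi',g(Y)\psi\rangle}{[N+1]},
\]
so that $J(1)=P_j$. Let $\cD$ and $\cD_2$ be the operators on $R[y]$ given by the two elements that kill $\psi'$. Then $J$ vanishes on their images. By \eqref{FFstar}, $\bar\cD$ is multiplication by a monomial times $FF^*$.

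An $i$-fold commutator with $Y$ is divisible by $\hbar^i$. Taylor's formula therefore gives
\begin{equation}\label{diffop}
\cD=\sum_{i\ge0}d_i\,(\hbar\partial_y)^i,\qquad d_i\in R[y],\qquad \bar d_0\doteq FF^*,
\end{equation}
where $\bar d_1$ is a unit times the restriction of $\{X',Y\}$ to the $e$-line.

\begin{lemmaN}\label{shiftlem}
For each $g\in R[y]$ there is an element $\nu*g\in R[y]$ with $LJ(g)=J(\nu*g)$ and $\overline{\nu*g}=\bar\nu\,\bar g$. Here $\bar\nu$ does not depend on $g$, and $\bar\nu\doteq\lambda$ on $\{F=0\}$.
\end{lemmaN}

\begin{proof}
Add to the graph a $1$-colored loop parallel to the knot, which passes just inside the four vertices. Next to a strand of color $c$, insert the projector onto the color $c+1$ if the strand points upward, and onto $c-1$ if it points downward. A full twist of the loop around the strand has eigenvalues $q^c$ and $q^{-c-2}$. So each projector is an $R$-linear combination of no twist and one full twist.

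At each vertex, the loop transfers one strand from the $(N-j)$-cable to the $j$-cable, and the smaller Jones--Wenzl projectors are absorbed by the $N$-th. The result is the graph for $j+1$, multiplied by $\pm([N-j]/[N-j+1])^2$. The loop and $g(Y)$ together form a skein in the thickened $4$-holed sphere, whose reduction is the product of their reductions. This proves everything except the formula for $\bar\nu$.

At $\hbar=0$, the loop becomes the trace of a product of four eigenprojectors of meridians, up to a monomial. On the downward strands, both the direction of travel and the change of color are reversed. Hence either all four projectors are $\pi_i=e_if_i/(1-\mu_i)$, or all four are $1-\pi_i$. Which case occurs depends only on our conventions, and not on $\beta$.

In the first case the trace is the holonomy of the lines $\langle e_i\rangle$ along the knot. A cup contributes $1$, and a cap contributes $\rho\,f'_{\rm down}/f'_{\rm up}$, where $\rho=(1-\mu)/(1-Q/\mu)$. So the trace is $\doteq\lambda\rho^2$. In the second case it is the holonomy of the quotient lines, which is $\doteq(\lambda\rho^2)^{-1}$. The factor ${N\brack j}^2$ contributes $\rho^{-2}$. So $\bar\nu\doteq\lambda$ in the first case, and $\bar\nu\doteq\lambda^{-1}\rho^{-4}$ in the second.

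For the unknot ($u=1$) we have $\lambda\doteq\rho^{-1}$ and $P_j={N\brack j}$. Proposition \ref{upperprop} below uses only the part of the lemma already proved, and for the unknot it gives $\bar\nu\doteq\rho^{-1}$. So the first case holds.
\end{proof}

We take $L=\bar\nu$ as the last substitution in \eqref{subst}.

\subsection{Step 2: No Extra Factors}

\begin{propositionN}\label{upperprop}
In $k[L]$, the polynomial $A^Q_K$ divides $\prod_{F(y)=0}\big(L-\bar\nu(y)\big)$, and its degree is the order of $\widehat A_K$.
\end{propositionN}

\begin{proof}
The curve $X'$ meets $X$ in $2u$ points, so $\cD$ raises degrees by at most $u$. The coefficient of $y^{i+u}$ in $\cD y^i$ has nonzero reduction, and so it is a unit of $R'$. Hence $\mathcal N=J(R'[y])$ is finitely generated over $R'$. It is torsion-free and stable under $L$.

By Lemmas \ref{goodlem} and \ref{linelem}, the reductions of $\cD$ and $\cD_2$ generate the ideal $(F)$ of $k[y]$. So $\mathcal N/\hbar\mathcal N$ is a quotient of $k[y]/(F)$, on which $L$ acts by $\bar\nu$.

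Let $\mathcal C\subset\mathcal N$ be the span of the $L^iJ(1)$, and let $r$ be its rank. By Nakayama's lemma, $J(1),\dots,L^{r-1}J(1)$ is a basis of $\mathcal C$. So the monic minimal recurrence has coefficients in $R'$, and it reduces to the characteristic polynomial of $L$ on $\mathcal C/\hbar\mathcal C$.

The saturation of $\mathcal C$ in $\mathcal N$ gives the same characteristic polynomial. Indeed, the quotient of the two lattices has finite length, so the kernel and cokernel of $\hbar$ on it have the same composition factors as $k[L]$-modules. The reduction of the saturation embeds in $\mathcal N/\hbar\mathcal N$, and the proposition follows.
\end{proof}

\subsection{Step 3: The First Factor}
Let $\K\supset k$ be a field that contains a root $y_1$ of $F_1$. This is a simple root of $FF^*$. Solving order by order in $\hbar$ using \eqref{diffop}, we get
\[
\K[[y-y_1,\hbar]]=\K[[\hbar]]\oplus\im\cD .
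\]
For $s\in R[y]$, let $\pi(s)\in\K[[\hbar]]$ be its component in the first summand. The constant term of $\pi(s)$ is $\bar s(y_1)$, and all its coefficients lie in $k(y_1)$. Since $F_1$ is irreducible over $k$, whether $\pi(s)$ vanishes does not depend on $\K$ or $y_1$.

\begin{propositionN}\label{firstprop}
If $J(s)=0$, then $\pi(s)=0$.
\end{propositionN}

\begin{proof}
We may assume that $s$ has polynomial coefficients. Use the root $y_1$ of Lemma \ref{mainbranch}, which is a power series in $M-1$ without constant term. The decomposition above then holds over $\C(a^{1/2})[[M-1]]$, so $\pi(s)\in\C(a^{1/2})[[M-1,\hbar]]$.

Fix a large $j$, and put $M=e^{j\hbar}$. The curve $Y$ encloses the colors $N-j$ and $j$. So $J$ vanishes on the multiples of
\[
\Pi_j=\prod_{i=0}^j(Y-\chi_{N-2i}),
\]
and $\bar\Pi_j$ is a unit times $y^{j+1}$. Hence $E=\C(a^{1/2})[[\hbar]][y]/(\Pi_j)$ is a finite free module that is also a quotient of $\C(a^{1/2})[[y,\hbar]]$. The image of $\im\cD$ in $E$ is a submodule, so it is closed. Modulo this image, $s$ equals $\pi(s)|_{M=e^{j\hbar}}$.

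Suppose this series is nonzero. Then $1$ is a linear combination of $s$, a multiple of $\Pi_j$ and an element of $\im\cD$. By linear algebra we may take the coefficients in $\C(A,a^{1/2})$. Setting $a^{1/2}=A^N$ for large $N$ gives $P_j(q,q^N)=0$. This is false, since $P_j(q,q^N)$ equals $\pm\binom Nj$ at $q=1$.

So $\pi(s)$ is divisible by $M-e^{j\hbar}$ for infinitely many $j$, and therefore it is zero.
\end{proof}

Let $s_0,s_1\in R[y]$ be the elements that Lemma \ref{shiftlem} attaches to the operators $\widehat A_K$ and $L\widehat A_K$ applied to $J(1)$. Then
\begin{equation}\label{si}
J(s_i)=0,\qquad \bar s_i\equiv\bar\nu^{\,i}\,A^Q_K(\bar\nu)\pmod F .
\end{equation}
By Proposition \ref{firstprop}, $A^Q_K(\bar\nu)$ vanishes on $\{F_1=0\}$.

\subsection{Step 4: The Second Factor}
We need a formal version of L\"uroth's theorem. Let $\cO$ be a power series ring over $\C$, with maximal ideal $\mathfrak m$ and fraction field $\K$. Put $B=\cO[[\eta]]$.

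\begin{lemmaN}\label{luroth}
Let $W=\frac c2\eta^2+\cdots\in B$, with $c\neq0$ and $W\not\equiv0\pmod{\mathfrak m}$. Then $B\cap\K[[W]]=\cO[[g]]$ for some $g\in B$ whose reduction modulo $\mathfrak m$ vanishes to a finite order $m\ge2$.
\end{lemmaN}

\begin{proof}
By Weierstrass preparation, $B$ is finite over $\cO[[W]]$. Put $E=\mathrm{Frac}(B)\cap\K((W))$ and $B_1=B\cap E=B\cap\K[[W]]$. The ring $B_1$ is finite over $\cO[[W]]$, so it is closed in $B$. Since $\eta\notin E$, the degree $m$ of $\eta$ over $E$ is at least $2$.

As $B$ is normal, the minimal polynomial of $\eta$ over $E$ has coefficients in $B_1$. It divides the Weierstrass polynomial of $W(T)-W(\eta)$. Modulo $\mathfrak m$, all roots of that polynomial are series of order exactly one in $\eta$. So the constant term $g$ of the minimal polynomial has order $m$ modulo $\mathfrak m$.

It follows that $B$ is free of rank $m$ over $\cO[[g]]\subset B_1$. Comparing degrees gives $E=\mathrm{Frac}\,\cO[[g]]$. Since $\cO[[g]]$ is normal, it equals $B_1$.
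\end{proof}

\begin{propositionN}\label{secondprop}
The function $A^Q_K(\bar\nu)$ vanishes on all of $\{F=0\}$.
\end{propositionN}

\begin{proof}
We view $\{F=0\}$ as a surface with coordinates $(y,M,a^{1/2})$. Suppose that $A_K^Q(\bar\nu)$ is not identically zero on some component. By Proposition \ref{factorprop}, this component contains a point $p$ at which $F_1=0$, $\partial_yF_1\neq0$, and $(\mu,Q)$ is good.

Let $\cO$ be the completed local ring of the $(M,a^{1/2})$-plane at the image of $p$. Let $y_1\in\cO$ be the root of $F_1$ through $p$, and put $\eta=y-y_1$. There is a height one prime $\mathfrak p$ of $B=\cO[[\eta]]$ that contains $F$ but not $A^Q_K(\bar\nu)$.

\emph{The coefficient $d_1$ is a unit at $p$.} Since $p$ is a multiple root of $F$, the differential $dX'$ vanishes on the tangent direction of the bottom $e$-line. So does $d\Omega$, but $dY$ does not. Hence $\{X',Y\}(p)\ne0$ if and only if $dX'\wedge d\Omega\ne0$ at $p$. On the plane $X'=\bar\chi_N$, the polynomial $\Omega$ is the product of the equations of the two top lines. By Lemma \ref{goodlem}, $p$ lies on only one of them. So $dX'\wedge d\Omega\neq0$.

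\emph{A Gaussian integral.} Rewrite \eqref{diffop} as $\cD=\sum_i(\hbar\partial)^i\circ\tilde d_i$, where $\tilde d_i\equiv d_i\pmod\hbar$. For $w\in B[[\hbar]]$, define $\theta_0=1$ and $\theta_{i+1}=w\theta_i+\hbar\theta_i'$. Since $d_0$ vanishes at $p$ and $d_1$ does not, the equation
\[
\sum_i(-1)^i\theta_i\tilde d_i=0
\]
can be solved order by order in $\hbar$, with $\bar w$ equal to a unit times $F$. (The sum converges at each order because $\eta$ divides $\bar w$.) Put
\[
W=\int_0^\eta\bar w,\qquad \omega=\exp\int_0^\eta\frac{w-\bar w}\hbar .
\]
Then $W'$ is squarefree, $W$ satisfies the hypotheses of Lemma \ref{luroth}, and $\omega$ is a unit.

Choose a coordinate $t\in\K[[\eta]]$ with $W=ct^2/2$. Define a continuous $\K[[\hbar]]$-linear functional $I$ on $1$-forms by
\[
I(t^{2n}dt)=(2n-1)!!\,(-\hbar/c)^n,\qquad I(t^{2n+1}dt)=0 .
\]
This is the formal integral against $e^{W/\hbar}$, and it kills every form $\hbar\,dh+h\,dW$. By the choice of $w$ and integration by parts, $I(\omega\,\cD h\,d\eta)=0$ for all $h\in\K[[\eta,\hbar]]$. Proposition \ref{firstprop} and \eqref{si} therefore give $I(\omega s_i\,d\eta)=0$ for $i=0,1$.

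Write $\omega s_i=\sum_n\hbar^n\sigma_n$ with $\sigma_n\in B$. Under $I$, multiplication by $\hbar$ may be replaced by the operator $-W'\int_0^\eta$. So define $S_i\in\eta B$ by
\[
S_i'=\sum_n\Big(-W'\!\int_0^\eta\Big)^n\sigma_n .
\]
Then $I(dS_i)=0$. Since $S_i$ does not involve $\hbar$, it is even in $t$, so $S_i\in\K[[W]]$. By Lemma \ref{luroth}, we can write $W=W_1(g)$ and $S_i=T_i(g)$. By \eqref{si},
\begin{equation}\label{pullback}
T_i'(g)\,g'\equiv\bar\omega\,\bar\nu^{\,i}A^Q_K(\bar\nu)\pmod{W'},\qquad W'=W_1'(g)\,g' .
\end{equation}

\emph{The contradiction.} By \eqref{pullback}, neither $g'$ nor $T_0'(g)$ lies in $\mathfrak p$. So $W_1'(g)$ lies in $\mathfrak q=\mathfrak p\cap\cO[[g]]$. Every prime of $B$ over $\mathfrak q$ has height one and contains $W_1'(g)$. Since $W'$ is squarefree, none of these primes contains $g'$. So the geometric fiber over $\mathfrak q$ consists of $m$ distinct points, and \eqref{pullback} holds at each of them.

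The functions $T_i'(g)$ are constant on this fiber, and $T_0'(g)$ is nonzero there. Hence $\bar\nu=T_1'(g)/T_0'(g)$ is constant on the fiber, and so is $A_K^Q(\bar\nu)$. By \eqref{pullback}, $\bar\omega/g'$ is then constant on the fiber as well, say equal to $c_0$.

By Euler's formula for the inverse different, the trace of $\bar\omega/g'$ lies in $\cO[[g]]$. So $mc_0\in\cO[[g]]/\mathfrak q$, and $\bar\omega=c_0g'$ in the local ring $B/\mathfrak p$. But $\bar\omega$ is a unit, while $g'$ lies in the maximal ideal because $m\ge2$.
\end{proof}

\subsection{Proofs of Theorems \ref{mainthm} and \ref{irredthm}}
By Proposition \ref{platprop} and Lemma \ref{goodlem}, the roots of $\Aug_K$ over $\overline{\Q(\mu,Q)}$ are, up to a common monomial, the values of $\lambda$ at the roots of $F$. By Propositions \ref{upperprop} and \ref{secondprop}, the roots of $A^Q_K$ are the values of $\bar\nu\doteq\lambda$ at the same points. This proves Theorem \ref{mainthm}.

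If $K$ is not exceptional, then $F\doteq F_1$ is absolutely irreducible, by Proposition \ref{factorprop}. So $\prod_{F(y)=0}(L-\bar\nu(y))$ is a power of an irreducible polynomial. By Lemma \ref{mainbranch}, exactly one of its roots has a pole along $\mu=1$, so it is itself irreducible. It has degree $(u+1)/2$, and by Proposition \ref{upperprop} it equals $A^Q_K$ up to a factor in $k$. The same proposition gives the order of $\widehat A_K$. The statement for exceptional knots follows from Proposition \ref{factorprop}. This proves Theorem \ref{irredthm}. \qed

\section{Symmetric-Colored Polynomials}\label{symsec}

Transposing the color replaces $q$ by $q^{-1}$ and multiplies the invariant by $(-1)^j$ \cite{TVW}. On recurrences, this has the effect $(q,M,L)\mapsto(q^{-1},M^{-1},-L)$. So Theorems \ref{mainthm} and \ref{irredthm} also hold for the symmetric-colored HOMFLY-PT polynomials, with $M$ inverted in \eqref{subst}. Passing to the reduced polynomials multiplies $L$ by a rational function of $\mu$ and $Q$, and does not change the order of the recurrence.

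In particular, the sequence encoded by the $u$-vertex quiver of \cite{SW,Hi} satisfies a recurrence of order at most $(u+1)/2$. This order is minimal whenever $K_{u/v}$ is not exceptional.

\end{document}
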